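\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Eq}{\mathbf{E}^W}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Zb}{\bar Z}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Chaos at Fixed Temperatures for the\\ Continuum Directed Random Polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fisher and Huse predicted that a long directed polymer changes its route under any change of temperature, even though its environment stays the same. We prove this for the continuum directed random polymer in dimension $1+1$. For two polymers of length $T$ in the same white noise, at inverse temperatures $\beta\neq\beta'$, the expected fraction of time spent within distance $w\ge1$ of each other is at most $Cw^{3/8}T^{-1/24}(\log T)^2/|\beta-\beta'|$. The temperatures may be fixed, or may approach each other at a small polynomial rate. The proof uses the short time scales that make the polymer singular with respect to Wiener measure. From them we build a perturbation of the noise that is almost invisible to one polymer and acts on the other as a potential.
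\end{abstract}

\section{Introduction}

A directed polymer is a random path that is rewarded for visiting favorable parts of a random environment \cite{HH}. In one space dimension the reward confines the path to a narrow corridor chosen by the environment, so two independent samples at the same temperature typically stay close together. For the continuum model, Das and Zhu \cite{DZ} proved that the position of the point-to-point polymer at a fixed fraction of its length is within a bounded distance of a point determined by the environment.

It is natural to ask whether the corridor depends on the temperature. Following the work of Bray and Moore on spin glasses \cite{BM}, Fisher and Huse \cite{FH} predicted that it does, in a drastic way: two long polymers in the same environment, at arbitrarily close but distinct temperatures, should be apart for almost all of their length. This is called \textbf{temperature chaos}; see \cite{SY} for a detailed physical study.

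The analogous statement for a change of \textit{environment} is better understood. Chatterjee \cite{Ch} showed that it follows from a sublinear bound on the variance of the free energy, and Ganguly and Hammond \cite{GH} located its onset in Brownian last passage percolation. Those arguments use the fresh randomness introduced by the perturbation, and a change of temperature introduces none. Among mean field spin glasses, temperature chaos holds for some models \cite{Pa} and fails for others \cite{Su}.

The closest earlier work is that of Ganguly, Ginsburg and Himwich \cite{GGH}, who study temperature chaos for the same model as we do. To our knowledge, their chaos theorem decouples the free energies in a limit where the ratio of the two inverse temperatures diverges, and no result covers a fixed ratio. They also prove that the path measures at distinct temperatures are mutually singular. This is a property of infinitesimal scales, and it does not prevent the two paths from staying within unit distance of each other.

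In this paper we prove the prediction, in the sense of vanishing overlap, for the continuum directed random polymer of Alberts, Khanin and Quastel \cite{AKQ}. For \textit{any} fixed $\beta\ne\beta'$ and $\epsilon>0$, the two polymers of length $T$ are more than $T^{1/9-\epsilon}$ apart for all but a vanishing fraction of the time. The overlap at bounded distance also vanishes when $\beta'$ tends to $\beta$ more slowly than $T^{-1/24+\epsilon}$. We do not reach the predicted threshold $T^{-1/6}$, and we do not prove that the free energies decorrelate.

Our starting point is the singularity theorem of \cite{AKQ}. There the path measure is built from its finite dimensional distributions, and the time axis is cut into many short intervals. On each interval the noise near the path carries a weak signal that $\beta\neq0$, and together these signals make the measure singular with respect to Wiener measure. In \cite[Section 8]{GGH} the noise along the path is used to recover the value of $\beta$. We turn this signal into a local Gaussian field $\psi$ whose average along a polymer is its inverse temperature, up to a polynomially small error. The main new step is to \textit{perturb the noise} in the direction $\psi-\beta$, in a tube around the polymer at inverse temperature $\beta$. Gaussian integration by parts then bounds the overlap in terms of the variance of the free energy. As in \cite{Ch}, it is the smallness of this variance that produces chaos.

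Section 2 explains the argument informally. Section 3 collects what we need about white noise and the stochastic heat equation. The main result, Theorem \ref{main}, is stated and proved in Section 4. Section 5 treats fixed endpoints, the low temperature limit and the intersection local time.

\section{Heuristics and Motivation}

Nothing in this section is used in the proofs.

\subsection{A Heuristic Description of Temperature Chaos}

Suppose that the two polymers share a corridor of length $T$. The free energy of this corridor is a sum of about $T$ local terms, and the terms at $\beta'$ are not exactly proportional to those at $\beta$. The discrepancies should add up like independent variables, to a total of order $|\beta-\beta'|T^{1/2}$. But the optimal free energy fluctuates only on the scale $T^{1/3}$. The same corridor therefore cannot be optimal at both temperatures once $|\beta-\beta'|\gg T^{-1/6}$. This is the argument of \cite{FH}. Its weak point is the assumed independence: the corridor was selected by the environment, and the selection can correlate the local terms over long distances.

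\subsection{Polymers with Doubled Edges}

There is a toy model in which the difficulty disappears. Replace every edge of a directed lattice by two parallel edges, with weights $a_1$ and $a_2$. The sequence of vertices visited by the polymer at inverse temperature $\beta$ depends only on the sums $e^{\beta a_1}+e^{\beta a_2}$. Moving $(a_1,a_2)$ along a level curve of this sum has no effect on that polymer, but it does change $e^{\beta'a_1}+e^{\beta'a_2}$. Each edge thus has a degree of freedom that took no part in selecting the corridor.

In the continuum, short scales provide an approximate substitute. Amplifying the noise at a small spatial scale $\sigma$ acts like a constant potential of strength proportional to $\beta^2$. Adding a constant to the noise acts like a potential of strength proportional to $\beta$. A suitable combination of the two has no effect at inverse temperature $\beta$ and has an effect of order $\beta'-\beta$ at $\beta'$.

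Apply this combination along a corridor of length $T$. Its squared norm is about $T/\sigma$. The cancellation is imperfect, with an error of order $\sigma^{3/2}$ per unit time. Even if all these errors add up, a Cram\'er--Rao type inequality gives
\[
|\beta-\beta'|\times\text{overlap}\ \lesssim\ T^{1/3}\big(T/\sigma+T^2\sigma^3\big)^{1/2}.
\]
For $\sigma=T^{-1/4}$ the right hand side is of order $T^{23/24}$, which is $o(T)$.

\section{White Noise and the Stochastic Heat Equation}

\subsection{Integration by Parts for White Noise}

Let $W$ be a white noise on $[0,T]\times\R$, viewed as a Gaussian process $W(h)$ indexed by $H=L^2([0,T]\times\R)$. We write $\E$ and $\|\cdot\|_p$ for expectation and $L^p$ norms over the noise, $D$ for the Malliavin derivative, and $\delta$ for its adjoint. The following identities are in \cite[Section 1.3]{Nu}. For $F\in\mathbb D^{1,2}$, $h\in H$ and $u\in\mathbb D^{1,2}(H)$,
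\begin{align}
FW(h)&=\delta(Fh)+\langle DF,h\rangle, \label{product}\\
\E\langle DF,u\rangle&=\E\big[(F-\E F)\,\delta(u)\big], \label{duality}\\
\E\,\delta(u)^2&=\E\|u\|_H^2+\E\Tr(Du\circ Du). \label{isometry}
\end{align}
Here $Du$ is the Hilbert--Schmidt operator that sends $h$ to the derivative of $u$ in the direction $h$.

If $F=\sum_nF_n$ is the Wiener chaos decomposition of $F$, set
\[
\tn{F}_\lambda^2=\sum_{n\ge0}\lambda^{2n}\E F_n^2 .
\]
This norm is multiplicative for variables that depend on the noise in disjoint time intervals. Hypercontractivity \cite[Chapter 5]{Ja} says that $\|F\|_p\le\tn{F}_{\sqrt{p-1}}$ for $p\ge2$. The operator $\delta$ maps the $n$th $H$-valued chaos into the chaos of order $n+1$, and by \eqref{isometry} its squared norm there is at most $n+1\le2^n$. Consequently
\begin{equation}\label{divergence}
\|\delta(g)\|_p^2\le(p-1)\iint\tn{g(t,x)}_\lambda^2\,dt\,dx,\qquad\lambda=\sqrt{2(p-1)}.
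\end{equation}

\subsection{Properties of the Partition Functions}

Let $\varrho(t,x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. Let $Z_\beta(s,y;t,x)$ be the solution of
\[
\partial_tZ=\tfrac12\partial_x^2Z+\beta WZ
\]
started from $\delta_y$ at time $s$. Its chaos expansion is
\begin{equation}\label{chaos}
Z_\beta(s,y;t,x)=\sum_{n\ge0}\beta^n\!\!\int_{s<s_1<\dots<s_n<t}\int_{\R^n}\prod_{j=0}^n\varrho(s_{j+1}-s_j,x_{j+1}-x_j)\prod_{j=1}^nW(ds_j\,dx_j),
\end{equation}
with $(s_0,x_0)=(s,y)$ and $(s_{n+1},x_{n+1})=(t,x)$. We put
\[
\Zb_\beta(s,y;t,x)=\frac{Z_\beta(s,y;t,x)}{\varrho(t-s,x-y)},\qquad Z_\beta(s,y;t,*)=\int Z_\beta(s,y;t,x)\,dx .
\]
From now on $b\ge1$ is fixed but arbitrary, and all inverse temperatures lie in $[1/b,b]$. Constants $C$ may change from line to line. They depend only on $b$ and on the order of the moment being estimated.

\begin{theorem}\label{properties}
The field $Z_\beta$ has the following properties, for every $p\ge2$.
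\begin{enumerate}[i.]
\item It is continuous and positive and satisfies the Chapman--Kolmogorov equations. The variable $\Zb_\beta(s,y;t,x)$ has mean one and depends only on the noise in $[s,t]\times\R$.
\item $D_{r,\xi}Z_\beta(s,y;t,x)=\beta Z_\beta(s,y;r,\xi)Z_\beta(r,\xi;t,x)\ind{s<r<t}$.
\item If $t-s\le3$, then $\|\Zb_\beta(s,y;t,x)\|_p+\|\Zb_\beta(s,y;t,x)^{-1}\|_p\le C$.
\item If $t-s\in[\frac13,1]$ and $|h|\le1$, then
\[
\|\Zb_\beta(s,y;t,x+h)-\Zb_\beta(s,y;t,x)\|_2\le C|h|^{1/2},
\]
and the same holds for increments in $y$.
\item If $T\ge1$, then $\|Z_\beta(0,0;T,*)^{-1}\|_p+\|\Zb_\beta(0,0;T,0)^{-1}\|_p\le C^T$.
\item For $T\ge T_0(b)$, both $\log Z_\beta(0,0;T,*)$ and $\log Z_\beta(0,0;T,0)$ have variance at most $CT^{2/3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is contained in \cite[Theorem 3.1]{AKQ}; see also \cite{AJRS}. Part (ii) follows by differentiating \eqref{chaos} term by term.

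By shear invariance and scaling, $\Zb_\beta(s,y;t,x)$ has the law of $\Zb_\gamma(0,0;1,0)$ with $\gamma=\beta(t-s)^{1/4}\le2b$. The second moment of this variable is finite and increasing in $\gamma$. Since $\tn{\Zb_\gamma}_\lambda=\|\Zb_{\lambda\gamma}\|_2$, hypercontractivity bounds the positive moments in (iii). All negative moments of $\Zb_{2b}(0,0;1,0)$ are finite by \cite{MF}. By \eqref{chaos}, $\Zb_\gamma$ is a conditional expectation of a copy of $\Zb_{2b}$ built from a correlated noise. Jensen's inequality therefore makes the bound uniform in $\gamma\le2b$.

For (iv), shear invariance reduces the claim to $s=x=y=0$, and time reversal handles increments in $y$. By the It\^o isometry and (iii), $\E|Z_\beta(0,0;t,h)-Z_\beta(0,0;t,0)|^2$ is at most
\[
Ch^2+C\int_0^t\!\!\int|\varrho(t-r,h-\xi)-\varrho(t-r,\xi)|^2\varrho(r,\xi)^2\,d\xi\,dr .
\]
For $r\le t/2$ the difference of heat kernels is at most $C|h|$. For $r\ge t/2$ the factor $\varrho(r,\xi)$ is bounded, and the squared difference has integral at most $C|h|$. Dividing by the heat kernel gives (iv).

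For (v), cut $[0,T]$ into $\lceil T\rceil$ equal intervals. By (i), each partition function is an average, over a Brownian motion or bridge, of a product of $\lceil T\rceil$ independent factors $\Zb_\beta$. Apply Jensen's inequality and (iii).

Part (vi) is the only input that relies on exact formulas. The tail bounds of Corwin and Ghosal \cite{CG1,CG2}, for narrow wedge and for flat initial data, give constants such that
\[
\operatorname{Prob}\big(|\log Z+T/24|>aT^{1/3}\big)\le Ce^{-ca}\qquad(a>0,\ T\ge T_0)
\]
for $Z=Z_1(0,0;T,0)$ and $Z=Z_1(0,0;T,*)$. The latter has the law of the solution with flat data, by time reversal. Scaling converts inverse temperature $\beta$ and length $T$ into inverse temperature $1$ and length $\beta^4T$, up to a deterministic factor.
\end{proof}

\section{Two Polymers in the Same Noise}

\subsection{Finite Dimensional Distributions}

\begin{definition}[\cite{AKQ}]\label{polymer}
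Given $W$, the polymer of length $T$ at inverse temperature $\beta$ is the continuous process $X$ with $X_0=0$ whose density at times $0<t_0<\dots<t_N<T$ is $\Theta_\beta(\vx)/Z_\beta(0,0;T,*)$, where
\[
\Theta_\beta(\vx)=Z_\beta(0,0;t_0,x_0)\prod_{n=0}^{N-1}Z_\beta(t_n,x_n;t_{n+1},x_{n+1})\;Z_\beta(t_N,x_N;T,*).
\]
\end{definition}

Let $X$ and $X'$ be polymers at inverse temperatures $\beta$ and $\beta'$ that are independent given $W$. We write $\Eq$ for expectation over the paths given $W$, and $\PP$, $\EE$ for the joint law of noise and paths and its expectation. The case $\beta=\beta'$ is allowed in this subsection.

A \textit{segment} is a triple $z=(s,y,y')$, which stands for the two points $(s,y)$ and $(s+1,y')$. Write $Z_\beta(z)$ and $\Zb_\beta(z)$ for the partition functions between these points, and set
\[
\Delta(z)=y'-y,\qquad\ell_z(t)=y+(t-s)\Delta(z),\qquad X[s]=(s,X_s,X_{s+1}).
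\]
For $s<t<s+1$, the density of $X_t$ given $W$ and $X[s]=z$ is
\[
f_\beta(z;t,x)=\frac{Z_\beta(s,y;t,x)Z_\beta(t,x;s+1,y')}{Z_\beta(z)} .
\]
We set $f_\beta=0$ at other times. Let $q(z;t,\cdot)$ be the corresponding Brownian bridge density. It is Gaussian, with mean $\ell_z(t)$ and variance $(t-s)(s+1-t)\le\frac14$. Parts (ii) and (iii) of Theorem \ref{properties} give
\begin{equation}\label{bridge}
D_{t,x}\log Z_\beta(z)=\beta f_\beta(z;t,x),\qquad\|f_\beta(z;t,x)\|_p\le Cq(z;t,x).
\end{equation}

The first lemma transfers estimates from deterministic segments to the segments selected by the polymers.

\begin{lemma}\label{transfer}
Let $0\le s\le T-1$. Let $R(z,z')$ be a jointly measurable family of random variables, indexed by pairs of segments starting at time $s$, that depends only on the noise in $[s,s+1]\times\R$. Then
\[
\EE\,|R(X[s],X'[s])|\le C\sup_{z,z'}\|R(z,z')\|_2 .
\]
\end{lemma}

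\begin{proof}
By Definition \ref{polymer}, the law of $X[s]$ given $W$ is $\Zb_\beta(z)\nu(dz)/\int\Zb_\beta\,d\nu$, where $\nu$ is the probability measure proportional to
\[
Z_\beta(0,0;s,y)\,\varrho(1,y'-y)\,Z_\beta(s+1,y';T,*)\,dy\,dy' .
\]
(If $s=0$ the first factor is a point mass, and if $s+1=T$ the last factor is $1$.) The measure $\nu$, and the analogous measure $\nu'$ for $X'$, are independent of the noise in $[s,s+1]\times\R$. By Jensen's inequality,
\[
\Eq|R|\le\iint|R(z,z')|\Zb_\beta(z)\Zb_{\beta'}(z')\,\nu(dz)\nu'(dz')\int\Zb_\beta^{-1}d\nu\int\Zb_{\beta'}^{-1}d\nu' .
\]
Condition on $\nu,\nu'$ and use H\"older's inequality with exponents $2,8,8,8,8$, together with Theorem \ref{properties}(iii).
\end{proof}

Taking for $R$ the integral of $f_\beta(z;t,x)$ over $|x-\ell_z(t)|>a$ and using \eqref{bridge}, we obtain
\begin{equation}\label{interpolation}
\PP\big(|X_t-\ell_{X[s]}(t)|>a\big)\le Ce^{-2a^2},\qquad s<t<s+1 .
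\end{equation}

\begin{lemma}\label{slopes}
Let $T\ge3$, let $t_n=t_0+n$ with $0<t_0<t_N<T$, and let $\Sigma=\sum_{n<N}\Delta(X[t_n])^2$. Then $\EE\,\Sigma^4\le CT^4$.
\end{lemma}

\begin{proof}
We use the size-biasing identity of \cite[Lemma 4.2]{AKQ}. With $Z=Z_\beta(0,0;T,*)$, the mean of $\Theta_\beta(\vx)$ is the Brownian density of $\vx$, so $\E[Z\,\Eq e^{\Sigma/4}]=2^{N/2}$. Two applications of the Cauchy--Schwarz inequality and Theorem \ref{properties}(v) give
\[
\EE\,e^{\Sigma/8}\le\big(\E[Z\,\Eq e^{\Sigma/4}]\big)^{1/2}\big(\E Z^{-1}\big)^{1/2}\le C^T .
\]
The claim follows from Markov's inequality.
\end{proof}

\subsection{Reading the Temperature from the Noise}

Let $0<\sigma\le\frac13$ and $\tau=\sigma^2/(\log\sigma)^2$. Define
\[
\kappa(x)=\ind{|x|\le1}-\ind{1<|x|\le2},\qquad k(t,x)=\tau^{-1}\ind{0<t<\tau}\,\kappa(x/\sigma).
\]
For $t\ge\tau$ put $k_{t,x}(r,\xi)=k(t-r,x-\xi)$ and
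\[
\psi(t,x)=W(k_{t,x}).
\]
Thus $\psi$ is a centered Gaussian field that does not depend on the temperature, and
\begin{equation}\label{knorms}
\|k\|_{L^1}=4\sigma,\qquad\E\psi(t,x)^2=4\sigma/\tau=4(\log\sigma)^2/\sigma .
\end{equation}
Two features of $k$ matter. It is constant on the set that a Brownian path is likely to visit in time $\tau$, and its integral in space is zero. Let $I_s=[s+\frac13,s+\frac23]$. For $t\in I_s$, the variable $\psi(t,x)$ depends only on the noise in $[s,s+1]\times\R$.

\begin{proposition}\label{thermometer}
Let $z$ be a segment starting at time $s$. Let $\chi$ be a deterministic measurable function with values in $[0,1]$ that vanishes for $t\notin I_s$ and is $1$-Lipschitz in $x$. Then for every $p\ge2$,
\[
\Big\|\iint\chi(t,x)f_\beta(z;t,x)\big(\psi(t,x)-\beta\big)\,dt\,dx\Big\|_p\le C\big(\sigma^{3/2}+\sigma^2\Delta(z)^2\big).
\]
\end{proposition}

\begin{proof}
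Take $z=(0,y,y')$ and drop the subscript $\beta$. By Theorem \ref{properties}(iii) and H\"older's inequality, it suffices to prove the bound, for all $p$, with $\chi f$ replaced by
\[
m(t,x)=\chi(t,x)f(z;t,x)\Zb(z)=\chi(t,x)q(z;t,x)\Zb(0,y;t,x)\Zb(t,x;1,y').
\]
Apply \eqref{product} to $m(t,x)\psi(t,x)$ and integrate. The integral commutes with $\delta$, since $\delta$ is continuous on $\mathbb D^{1,2}(H)$. We get
\begin{equation}\label{split}
\iint m\,(\psi-\beta)=\delta(g)+\iint\big(\langle Dm(t,x),k_{t,x}\rangle-\beta m(t,x)\big)\,dt\,dx,
\end{equation}
where $g=\iint m(t,x)k_{t,x}\,dt\,dx$.

We begin with the last term. Since $k_{t,x}$ is supported before time $t$, Theorem \ref{properties}(ii) gives
\[
\langle Dm(t,x),k_{t,x}\rangle=\frac{\beta\chi(t,x)}{\tau}\int_{t-\tau}^t\int\kappa\Big(\frac{x-\xi}{\sigma}\Big)\frac{Z(0,y;r,\xi)Z(r,\xi;t,x)Z(t,x;1,y')}{\varrho(1,y'-y)}\,d\xi\,dr .
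\]
If $\kappa$ is replaced by $1$, the Chapman--Kolmogorov equations turn the right hand side into exactly $\beta m(t,x)$. Moreover $|\kappa-1|\le2\cdot\ind{|\cdot|>1}$. By Minkowski's inequality and Theorem \ref{properties}(iii), the last term of \eqref{split} therefore has $L^p$ norm at most
\[
C\sup_{0<t-r<\tau}\operatorname{Prob}\big(|B_t-B_r|>\sigma\big),
\]
where $B$ is a Brownian bridge from $y$ to $y'$ on $[0,1]$. The increment has variance at most $\tau$ and mean at most $\tau|\Delta(z)|$ in absolute value. If $\tau|\Delta(z)|\le\sigma/2$, the probability is at most $2e^{-(\log\sigma)^2/8}\le C\sigma^{3/2}$. Otherwise $|\Delta(z)|\ge1/(2\sigma)$, and the probability is at most $1\le4\sigma^2\Delta(z)^2$.

It remains to bound $\delta(g)$. Fix $\lambda=\sqrt{2(p-1)}$ and let
\[
G(t,x)=\ind{t\in I_0}\,e^{-(x-\ell_z(t))^2}.
\]
For $|h|\le1$, the function $\chi q$ is at most $CG(t,x)$ at $(t,x+h)$, and its increment from $(t,x)$ to $(t,x+h)$ is at most $C|h|G(t,x)$. The two factors $\Zb$ in $m$ depend on disjoint time intervals. Their $\tn{\cdot}_\lambda$ norms, and those of their increments, are the $L^2$ norms of the same quantities at inverse temperature $\lambda\beta$. Parts (iii) and (iv) of Theorem \ref{properties}, with $\lambda b$ in place of $b$, yield
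\[
\tn{m(t,x+h)-m(t,x)}_\lambda\le C|h|^{1/2}G(t,x),\qquad|h|\le1 .
\]
Because $\int\kappa=0$,
\[
g(r,\xi)=\frac1\tau\int_r^{r+\tau}\int_{|h|\le2\sigma}\kappa(h/\sigma)\big(m(t,\xi+h)-m(t,\xi)\big)\,dh\,dt .
\]
Hence $\tn{g(r,\xi)}_\lambda\le C\sigma^{3/2}\tau^{-1}\int_r^{r+\tau}G(t,\xi)\,dt$. Jensen's inequality and \eqref{divergence} now give $\|\delta(g)\|_p^2\le C\sigma^3\iint G^2\le C\sigma^3$.
\end{proof}

\subsection{Separation of the Paths}

\begin{theorem}\label{main}
For every $b\ge1$ there is a constant $C$ such that, for all distinct $\beta,\beta'\in[1/b,b]$, all $T\ge3$ and all $w\ge1$,
\[
\EE\Big[\frac1T\int_0^T\ind{|X_t-X'_t|\le w}\,dt\Big]\le\frac{C\,w^{3/8}(\log T)^2}{|\beta-\beta'|\,T^{1/24}} .
\]
\end{theorem}

\begin{proof}
The left hand side is at most $1$ and $|\beta-\beta'|\le b$. We may therefore assume that $T$ is large and that $w\le T^{1/9}$. Put
\[
r=w+\log T,\qquad\sigma=(r/T)^{1/4},
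\]
so that $T^{-1/4}\le\sigma\le T^{-1/6}$. Let $\psi$ be the field of Section 4.2 for this $\sigma$. Fix $t_0\in\{\frac13,\frac23,1\}$, and let $t_n=t_0+n$ and $N=\lfloor T\rfloor-2$.

\medskip\noindent\textit{Step 1: the perturbation.}
For a segment $z$ starting at time $s$, let
\[
\chi_z(t,x)=\ind{t\in I_s}\min\big\{1,\,(r+1-|x-\ell_z(t)|)_+\big\}.
\]
This function satisfies the assumptions of Proposition \ref{thermometer}. Define
\[
\chi_X=\sum_{n<N}\chi_{X[t_n]},\qquad v_X=\chi_X\,(\psi-\beta),\qquad u=\Eq v_X .
\]
The summands of $\chi_X$ have disjoint supports, so $0\le\chi_X\le1$. Let $F=\log Z_{\beta'}(0,0;T,*)$. We will apply \eqref{duality} to $F$ and $u$.

Both are sufficiently regular. Indeed, for fixed $T$, parts (ii) and (iii) of Theorem \ref{properties} bound the $\mathbb D^{1,p}$ norm of $\Theta_\beta(\vx)$ by a constant times the Brownian density of $\vx$, for every $p$. The $\mathbb D^{1,p}(H)$ norm of $v_\vx$ is bounded uniformly in $\vx$. The partition functions have all negative moments by part (v). Since $u=\int\Theta_\beta(\vx)v_\vx\,d\vx/Z_\beta(0,0;T,*)$, the chain rule gives $u\in\mathbb D^{1,2}(H)$ and $F\in\mathbb D^{1,2}$, and we may differentiate under the integral sign.

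By \eqref{knorms} and Minkowski's inequality, $\iint\chi_z^2(\psi-\beta)^2$ has $L^2$ norm at most $Cr(\log T)^2/\sigma$ for every $z$. Lemma \ref{transfer} then gives
\begin{equation}\label{cost}
\E\|u\|_H^2\le\EE\|v_X\|_H^2\le\frac{CrT(\log T)^2}{\sigma}.
\end{equation}

\medskip\noindent\textit{Step 2: its effect on a second polymer.}
Let $Y$ be a polymer at inverse temperature $\gamma\in\{\beta,\beta'\}$, independent of $X$ given $W$. Let $J_\gamma(Y)\in H$ be the value of $D\log\Theta_\gamma(\vx)$ at $\vx=(Y_{t_0},\dots,Y_{t_N})$. By \eqref{bridge}, its restriction to $[t_0,t_N]\times\R$ is $\gamma\sum_{n<N}f_\gamma(Y[t_n];\cdot,\cdot)$. Therefore
\begin{equation}\label{effect}
\langle J_\gamma(Y),v_X\rangle=\gamma(\gamma-\beta)\sum_{n<N}\iint\chi_{X[t_n]}f_\gamma(Y[t_n];\cdot,\cdot)+\gamma\,\mathcal E(X,Y),
\end{equation}
where $\mathcal E(X,Y)=\sum_{n<N}e_n$ and
\[
e_n=\iint\chi_{X[t_n]}\,f_\gamma(Y[t_n];\cdot,\cdot)\,(\psi-\gamma).
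\]
We claim that
\begin{equation}\label{error}
\EE\,\mathcal E(X,Y)^2\le C\sigma^3T^2 .
\end{equation}
Write $|e_n|=R_n\big(\sigma^{3/2}+\sigma^2\Delta(Y[t_n])^2\big)$. Proposition \ref{thermometer} with $p=24$, and Lemma \ref{transfer} applied to the twelfth power, give $\EE R_n^{12}\le C$. We have
\[
|\mathcal E(X,Y)|\le\sigma^{3/2}\sum_{n<N}R_n+\sigma^2\max_{n<N}R_n\sum_{n<N}\Delta(Y[t_n])^2 .
\]
The maximum has $L^4(\PP)$ norm at most $CT^{1/12}\le C\sigma^{-1/2}$. The last sum has $L^4(\PP)$ norm at most $CT$, by Lemma \ref{slopes}. This proves \eqref{error}.

Now take $Y=X'$. Since $DF=\Eq J_{\beta'}(X')$, and $f_{\beta'}$ is the conditional density of $X'_t$, averaging \eqref{effect} gives
\[
\E\langle DF,u\rangle=\beta'(\beta'-\beta)\,\mathcal O+\beta'\,\EE\,\mathcal E(X,X'),\qquad\mathcal O=\EE\int_0^T\chi_X(t,X'_t)\,dt .
\]
By \eqref{duality}, \eqref{error} and Theorem \ref{properties}(vi),
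\begin{equation}\label{cramerrao}
|\beta-\beta'|\,\mathcal O\le CT^{1/3}\|\delta(u)\|_2+C\sigma^{3/2}T .
\end{equation}

\medskip\noindent\textit{Step 3: the divergence of the perturbation.}
Write $J=J_\beta$ and $\bar J=\Eq J(X)$. Let $a=\Eq\chi_X$, a function with values in $[0,1]$, and let $K$ denote convolution with $k$. Differentiating first the law of the path and then $\psi$, we find
\[
Du=S+aK,\qquad Sh=\Eq\big[v_X\,\langle J(X)-\bar J,h\rangle\big].
\]
The operator $aK$ is Hilbert--Schmidt, because $\iint a\le CrT$. We estimate the three terms in
\[
\Tr(Du\circ Du)=\Tr(S^2)+2\Tr(S\,aK)+\Tr\big((aK)^2\big).
\]

The last trace is zero. Indeed, $k$ is supported on positive times, so $k(t,x)k(-t,-x)=0$.

For the first trace, let $Y$ be a second polymer at inverse temperature $\beta$. The Cauchy--Schwarz inequality and the symmetry between $X$ and $Y$ give
\begin{align*}
\Tr(S^2)&=\Eq\big[\langle J(X)-\bar J,v_Y\rangle\,\langle J(Y)-\bar J,v_X\rangle\big]\\
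&\le\Eq\langle J(Y)-\bar J,v_X\rangle^2\le\Eq\langle J(Y),v_X\rangle^2 .
\end{align*}
Here $\gamma=\beta$, so the first term on the right of \eqref{effect} vanishes. This is the cancellation for which $v_X$ was designed. By \eqref{error},
\[
\E\Tr(S^2)\le C\sigma^3T^2 .
\]

For the middle term, $\Tr(S\,aK)=\Eq\langle J(X)-\bar J,aKv_X\rangle$. Only the restriction $J^\circ$ of $J$ to $[t_0,t_N]\times\R$ contributes. By \eqref{bridge}, the $L^2$ norm of $\iint f_\beta(z;\cdot,\cdot)^2$ is at most
\[
C\iint q(z;\cdot,\cdot)^2\le C\int_0^1(t(1-t))^{-1/2}dt\le C .
\]
Lemma \ref{transfer} therefore gives $\EE\|J^\circ(X)\|_H^2\le CT$. The operator norm of $K$ is at most $4\sigma$, by \eqref{knorms}. Together with \eqref{cost}, this yields
\[
\E|\Tr(S\,aK)|\le C\sigma\,T^{1/2}\big(\EE\|v_X\|_H^2\big)^{1/2}\le\frac{CrT(\log T)^2}{\sigma}.
\]

Substituting these estimates and \eqref{cost} into \eqref{isometry}, we conclude that
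\[
\E\,\delta(u)^2\le C\Big(\frac{rT(\log T)^2}{\sigma}+\sigma^3T^2\Big)\le Cr^{3/4}T^{5/4}(\log T)^2 .
\]

\medskip\noindent\textit{Step 4: conclusion.}
Since $\sigma^{3/2}T=r^{3/8}T^{5/8}$, inequality \eqref{cramerrao} becomes
\[
|\beta-\beta'|\,\mathcal O\le Cr^{3/8}T^{23/24}\log T .
\]
Let $t\in I_{t_n}$ with $n<N$. If $|X_t-X'_t|\le w$, then either $\chi_X(t,X'_t)=1$ or $|X_t-\ell_{X[t_n]}(t)|>\log T$. By \eqref{interpolation}, the second event has probability at most $C/T$. Hence
\[
\sum_{n<N}\int_{I_{t_n}}\PP(|X_t-X'_t|\le w)\,dt\le\mathcal O+C .
\]
As $t_0$ takes its three values, the intervals $I_{t_n}$ cover $[\frac23,N+\frac23]$. This is all of $[0,T]$ except for a set of length less than $3$. Sum the three bounds, divide by $T$, and use $r\le2w\log T$.
\end{proof}

\section{Generalizations}

\subsection{Point-to-Point Polymers}

Theorem \ref{main} also holds when both polymers are pinned to $0$ at time $T$, which is the setting of the localization result quoted in the introduction. Replace the endpoint $*$ by $0$ throughout Section 4. Parts (v) and (vi) of Theorem \ref{properties} cover this case. Lemma \ref{transfer} uses only that the terminal factor is independent of the noise in $[s,s+1]\times\R$. In Lemma \ref{slopes}, the Brownian expectation acquires the factor $\varrho(T-t_N,X_{t_N})$, which is at most $1$ for our choice of $N$. The bound on $\E Z^{-1}$ acquires the factor $\varrho(T,0)^{-1}\le C^T$. The rest of the proof is unchanged.

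\subsection{Polymers of Fixed Length at Low Temperature}

Brownian scaling turns a polymer of length $1$ at inverse temperature $B$ into one of length $T$ at inverse temperature $BT^{-1/4}$ \cite[Section 5.2]{AKQ}. The rescaling of the noise does not depend on the temperature, so it applies to both polymers at once. Taking $T=B^4$ in Theorem \ref{main} gives the following.

\begin{corollary}
Let $X,X'$ be polymers of length $1$ in the same noise, at distinct inverse temperatures $B\ge2$ and $B'\in[B/b,bB]$. Then for all $w\ge1$,
\[
\EE\int_0^1\ind{|X_t-X'_t|\le wB^{-2}}\,dt\le\frac{C\,w^{3/8}(\log B)^2}{|B'/B-1|\,B^{1/6}} .
\]
\end{corollary}

Here $B^{-2}$ is the width of the corridor in which a single polymer localizes. The two polymers thus occupy different corridors even when $B'/B\to1$, provided that $|B'/B-1|\ge B^{-1/6+\epsilon}$.

\subsection{The Intersection Local Time}

Let $p_\beta(t,\cdot)$ be the density of $X_t$ given $W$. The continuum analogue of the fraction of sites shared by two lattice polymers is
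\[
\mathcal R_T(\beta,\beta')=\frac1T\int_0^T\!\!\int p_\beta(t,x)\,p_{\beta'}(t,x)\,dx\,dt .
\]

\begin{corollary}
For every $\epsilon>0$, all distinct $\beta,\beta'\in[1/b,b]$ and all $T\ge3$,
\[
\E\,\mathcal R_T(\beta,\beta')\le\frac{C(b,\epsilon)\,T^{-1/24+\epsilon}}{|\beta-\beta'|}.
\]
\end{corollary}

\begin{proof}
For $s<t<s+1$ let $R_t(z,z')=\int f_\beta(z;t,x)f_{\beta'}(z';t,x)\,dx$. The expectation of $\int p_\beta p_{\beta'}\,dx$ at time $t$ equals $\EE R_t(X[s],X'[s])$. By \eqref{bridge},
\[
\|R_t(z,z')\|_p\le C\big((t-s)(s+1-t)\big)^{-1/2}e^{-(\ell_z(t)-\ell_{z'}(t))^2}.
\]
Lemma \ref{transfer}, with $s=0$ and $s=T-1$, shows that times within $\frac12$ of the endpoints contribute at most $C/T$. For all other times take $s=t-\frac12$. Split the expectation according to whether $|\ell_{X[s]}(t)-\ell_{X'[s]}(t)|$ exceeds $\log T$. Lemma \ref{transfer}, H\"older's inequality and \eqref{interpolation} give
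\[
\EE R_t\le\frac CT+C\Big(\PP(|X_t-X'_t|\le3\log T)+\frac CT\Big)^{1-1/p}.
\]
Average over $t$, apply Jensen's inequality and Theorem \ref{main}, and take $p$ large.
\end{proof}

\subsection{The Chaos Exponent}

The proof of Theorem \ref{main} would give a vanishing overlap from any variance bound of order $T^{3/4-\epsilon}$. The loss relative to the prediction of \cite{FH} occurs in \eqref{error}, where the errors from different time intervals are allowed to add up without cancellation. If the bound $\E\,\delta(u)^2\le T^{1+o(1)}$ could be achieved, then \eqref{cramerrao} would give chaos for $|\beta-\beta'|\ge T^{-1/6+\epsilon}$, the predicted range. We have not proved this. Separation of the paths on the full scale $T^{2/3}$, and asymptotic independence of the free energies at fixed $\beta\neq\beta'$, are also not settled by our argument.

\end{document}
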